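\documentclass[11pt]{article}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\T}{\mathbb T}
\newcommand{\M}{\mathbb M}\newcommand{\Ex}{\mathbb E}
\newcommand{\cE}{\mathcal E}\newcommand{\cR}{\mathcal R}\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}\newcommand{\cL}{\mathcal L}\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}\newcommand{\cH}{\mathcal H}\newcommand{\cX}{\mathcal X}
\newcommand{\CE}{\mathrm{CE}}\newcommand{\Ent}{\mathrm{Ent}}\newcommand{\rH}{\mathrm H}
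\newcommand{\C}{\mathsf C}\newcommand{\dd}{\,\mathrm d}\newcommand{\eps}{\varepsilon}
\newcommand{\ini}{\mathrm{in}}\newcommand{\ib}{{\bar\imath}}
\newcommand{\av}[1]{\langle#1\rangle}
\DeclareMathOperator{\dv}{div}

\title{Large deviations and the microscopic origin of gradient structures for reaction-cross-diffusion systems with size exclusion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We prove a full dynamical large deviation principle for lattice gases in which finitely many species exchange positions and react.
The exchange rates are positive and need not satisfy the gradient condition. The reactions need not satisfy detailed balance or any convexity condition.
The rate function is given by an energy-dissipation functional with cosh-type reactive part, and the proof uses neither uniqueness nor regularity for the limit system.
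In particular, we obtain the matching lower bound for the Glauber--Kawasaki process with arbitrary positive flip rates.
Finally, we show that for exchanges of range $L$ the rate function agrees, up to a relative error of order $L^{-d}$, with the functional recently proposed by Heinze.
\end{abstract}

\section{Introduction}

We study the microscopic origin of reaction-cross-diffusion systems with size exclusion,
\begin{equation}\label{eq:pde}
\partial_t\rho=\dv\big(\M(\rho)\nabla\log\rho\big)+\sum_{r\in R}\big(k_r^+\rho^{\alpha^r}-k_r^-\rho^{\beta^r}\big)(\beta^r-\alpha^r),
\qquad \sum_{i\in I}\rho_i=1,
\end{equation}
on the torus $\T^d$, with finite sets $I$ of species and $R$ of reactions. The standard example is the mobility
\begin{equation}\label{eq:MK}
\xi\cdot\M^K(\rho)\xi=\sum_{i,\ib\in I}K_{i\ib}\,\rho_i\rho_\ib\,|\xi_i-\xi_\ib|^2,\qquad K_{i\ib}=K_{\ib i},
\end{equation}
which gives the diffusion terms $\sum_\ib2K_{i\ib}\dv(\rho_\ib\nabla\rho_i-\rho_i\nabla\rho_\ib)$. For this mobility and $k_r^+=k_r^-$, Heinze \cite{Hei} formulated \eqref{eq:pde} as a gradient flow with a non-convex energy-dissipation functional $\cL$, and linked it to deterministic lattice systems by a lower limit inequality.

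An equation has many gradient structures. By the principle of Mielke, Peletier and Renger \cite{MPR}, the physical one is read off from the large deviations of an underlying particle system. Our first goal is to carry this out for \eqref{eq:pde}. We consider a lattice with $N^d$ sites, each occupied by exactly one particle. Nearby particles exchange positions at rates of order $N^2$ and react at rates of order one. For the empirical concentrations $\rho^N$ we prove
\begin{equation}\label{eq:informal}
\mathrm{Prob}(\rho^N\approx\rho)\asymp\exp\Big(-N^d\Big[\cH(\rho(0)|\rho^\ini)+\tfrac12\inf_{f,j}\cL(\rho,f,j)\Big]\Big),
\end{equation}
with matching upper and lower bounds for all paths. Here $\cH$ is the relative entropy and $f,j$ are diffusive and reactive fluxes.

Three difficulties meet in this problem. If the exchange rates depend on the species, the process is of non-gradient type, and $\M$ is given only by an infinite-dimensional variational formula. The functional $\cL$ is non-convex, in its highest order part as well as in its reactive part. Finally, no general uniqueness theorem for weak solutions of cross-diffusion systems is available (cf.\ \cite{HB,GHJ}), while the usual proof of the lower bound identifies the limit of a tilted process by uniqueness.

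Our second goal is to locate the gradient system of \cite{Hei} within \eqref{eq:informal}. For nearest-neighbour exchanges, the true mobility equals $\M^K$ only if all exchange coefficients coincide. For exchanges of range $L$, it equals $\M^K$ up to a relative error $O(L^{-d})$. Thus the functional of \cite{Hei} is the long-range limit of exact rate functions.

\paragraph{Relation to literature.}
Dynamical large deviations for the simple exclusion process go back to \cite{KOV}; see \cite{KL,MFT} for background. Adding spin flips gives the Glauber--Kawasaki process of \cite{DFL}. For it, \cite{JLV} proved the upper bound, and the lower bound for regular paths. The full lower bound was obtained in \cite{BL,LT} under structural conditions, which include concavity of the macroscopic birth and death rates. We are not aware of a proof without such conditions. Corollary~\ref{cor:GK} removes them in the setting of product initial laws.

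For non-gradient models with one conserved quantity, large deviations were studied in \cite{Q95,BFG}, building on Varadhan's method \cite{Var}. For several conserved species, the results known to us concern colourings of a single exclusion process \cite{QRV} and the stirring process \cite{CRW}. There the limit system is triangular or decoupled. We know of no earlier result for general species-dependent exchange rates, even without reactions.

The link between large deviations and gradient flows was developed in \cite{ADPZ,MPR,MPPR}; see also \cite{FG} for the zero range process. We use the formulation of large deviations as $\Gamma$-convergence of relative entropies \cite{Mar}, and energy-dissipation inequalities for the law of the process as in \cite{Fat,KJZ}. The regularization by a shift and a mollification comes from the chain rules in \cite{HMS,Hei}. Our recovery sequences are verified by Yau's relative entropy method \cite{Yau}, with corrected local Gibbs states as in \cite{FUY}. The additional ingredient is to prescribe the probability flux as well, by means of local divergence-free forms. The decomposition in Lemma~\ref{lem:hodge} is a version of Varadhan's theorem on closed forms (cf.\ \cite{Var,BS}). We give a short proof that combines orthogonal expansions, familiar from \cite{LOV}, with an argument on harmonic functions from \cite{Soa}.

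\paragraph{Structure of the paper.}
Section~\ref{s:strategy} explains the strategy for general Markov chains. Section~\ref{s:model} introduces the particle system and the gradient system, and Section~\ref{s:main} states the assumptions and results. Section~\ref{s:mob} analyses the mobility. We then prove compactness in Section~\ref{s:comp}, the lower limit inequality in Section~\ref{s:liminf} and the chain rule in Section~\ref{s:chain}. Section~\ref{s:rec} constructs recovery sequences and completes the proof of \eqref{eq:informal}. Section~\ref{s:range} treats long-range exchanges.

\section{Abstract strategy}\label{s:strategy}

Let $P$ be the law on $[0,T]$ of a Markov chain on a finite set $\Omega$, with jump rates $\mathsf r(\eta,\eta')$ and positive initial law $\mu^\ini$. For another law $Q$ on paths we write $q_t$ for its one-time marginals and $\rH(Q|P)$ for the relative entropy. We set $\av{U}_q=\sum_\eta q(\eta)U(\eta)$ and $\Ent(q)=\av{\log q}_q$.

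We will show that $N^{-d}\rH(\cdot|P_N)$ satisfies a lower limit inequality and admits recovery sequences. The first statement rests on the following inequality, in which energy, slope and dual dissipation potential are already visible.

\begin{lemma}[Microscopic energy-dissipation inequality]\label{lem:EDI}
If $t\mapsto q_t$ is Lipschitz, then for all $G\in C^1([0,T];\R^\Omega)$,
\begin{equation}\label{eq:EDI}
\begin{aligned}
\rH(Q|P)\ge{}&\tfrac12\Ent(q_0)+\tfrac12\Ent(q_T)-\av{\log\mu^\ini}_{q_0}+\big[\av{G_t}_{q_t}\big]_0^T-\int_0^T\av{\partial_tG_t}_{q_t}\dd t\\
&+\int_0^T\sum_{\eta,\eta'}\mathsf r(\eta,\eta')\Big(q_t(\eta)-\sqrt{q_t(\eta)q_t(\eta')}\,e^{G_t(\eta')-G_t(\eta)}\Big)\dd t.
\end{aligned}
\end{equation}
\end{lemma}
\begin{proof}
Let $\mathsf L$ be the generator and let $U_t$ be Lipschitz in time. The exponential of
\[
Y=U_T(\eta(T))-U_0(\eta(0))-\int_0^T(\partial_tU_t+e^{-U_t}\mathsf Le^{U_t})(\eta(t))\dd t
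\]
has mean one under $P$ for each starting point. Hence $\rH(Q|P)\ge\rH(q_0|\mu^\ini)+\Ex_QY$. Take $U=G+\frac12\log(q+\delta)$ and let $\delta\to0$. Here
\[
\int_0^T\av{\partial_t\log(q+\delta)}_q\dd t=-\delta\Big[\sum_\eta\log(q_t(\eta)+\delta)\Big]_0^T\to0,
\]
and the other terms converge boundedly.
\end{proof}

For recovery sequences we prescribe an approximate solution $\mu_t$ of the forward equation of a modified chain. The error is measured as follows.

\begin{lemma}[Yau's inequality]\label{lem:yau}
Let $q_t>0$ be the marginals of a chain with time-dependent rates $\hat{\mathsf r}$, and let $\mu\in C^1([0,T];(0,\infty)^\Omega)$. Then $\frac{\mathrm d}{\mathrm dt}\av{\log(q/\mu)}_q\le\av{V}_q$, where
\begin{equation}\label{eq:V}
V(\eta)=\frac1{\mu(\eta)}\Big(\sum_{\eta'}\big(\mu(\eta')\hat{\mathsf r}(\eta',\eta)-\mu(\eta)\hat{\mathsf r}(\eta,\eta')\big)-\partial_t\mu(\eta)\Big).
\end{equation}
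\end{lemma}
\begin{proof}
With $u=q/\mu$, the derivative equals $\sum q(\eta)\hat{\mathsf r}(\eta,\eta')\log\frac{u(\eta')}{u(\eta)}-\av{\partial_t\log\mu}_q$. Now use $\log z\le z-1$.
\end{proof}

\section{Particle system and gradient system}\label{s:model}

\subsection{Particle system}

Configurations are elements $\eta$ of $I^{\Z^d}$, or of $I^{\Z_N^d}$ with $\Z_N^d=(\Z/N\Z)^d$. We write $(\tau_x\eta)_z=\eta_{x+z}$ and $\tau_xu=u\circ\tau_x$. The configuration $\eta^{x,z}$ has the values at $x$ and $z$ exchanged. A function is \emph{local} if it depends on finitely many sites.

Let $\Sigma$ be the simplex of probability vectors on $I$. For $m\in\Sigma$, let $\nu_m$ be the product measure with marginal $m$. For local $u$, the mean $\tilde u(m)=\int u\dd\nu_m$ is a polynomial.

We fix a finite set $E\subset\Z^d\setminus\{0\}$ and local functions $c_e$, $e\in E$. For each $r\in R$ we fix a finite window $\Lambda_r\subset\Z^d$, two different patterns $\mathsf a^r,\mathsf b^r\in I^{\Lambda_r}$, and constants $k_r^\pm$. These data are subject to Assumption~\ref{ass} below.

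\begin{definition}[Reaction-exchange process]
For large $N$, let $P_N$ be the law on $[0,T]$ of the Markov chain on $I^{\Z_N^d}$ with the following transitions, for each $x\in\Z_N^d$:
\begin{itemize}
\item $\eta\to\eta^{x,x+e}$ at rate $N^2c_{x,e}$, where $c_{x,e}=\tau_xc_e(\eta)$ and $e\in E$;
\item on $x+\Lambda_r$, the pattern $\mathsf a^r$ is replaced by $\mathsf b^r$ at rate $k_r^+$, and $\mathsf b^r$ by $\mathsf a^r$ at rate $k_r^-$.
\end{itemize}
The initial law is $\mu_N^\ini=\bigotimes_x\rho^\ini(x/N)$. The empirical concentration $\rho^N_i(t)$ is the indicator function of the union of the cubes $x/N+[0,1/N)^d$ with $\eta_x(t)=i$.
\end{definition}

The set $\mathcal P$ of measurable maps $\T^d\to\Sigma$ is compact and metrizable in the weak-$^*$ topology. We regard $\rho^N$ as an element of the Skorokhod space $\cX=D([0,T];\mathcal P)$.

Let $\alpha_i^r$ and $\beta_i^r$ be the numbers of particles of species $i$ in $\mathsf a^r$ and $\mathsf b^r$. We put
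\[
\gamma^r=\beta^r-\alpha^r,\qquad A_r(m)=k_r^+m^{\alpha^r},\qquad B_r(m)=k_r^-m^{\beta^r},\qquad\omega_r=\log(k_r^+/k_r^-).
\]
All integer stoichiometric vectors with $\sum_i\alpha_i^r=\sum_i\beta_i^r$ arise in this way.

\subsection{Mobility}

A \emph{form} is a family $w=(w_e)_{e\in E}$ of functions on $I^{\Z^d}$ with $w_e(\eta^{0,e})=-w_e(\eta)$. Forms are paired by
\[
(g,w)_m=\frac12\sum_{e\in E}\int g_ew_e\dd\nu_m,
\]
and $cw$ denotes the form $(c_ew_e)_e$. A vector $\xi\in(\R^d)^I$ and a local function $F$ define the forms
\[
[\xi]_e=(\xi_{\eta_0}-\xi_{\eta_e})\cdot e,\qquad(\mathrm dF)_e=\sum_{x\in\Z^d}\big(\tau_xF(\eta^{0,e})-\tau_xF(\eta)\big).
\]

\begin{definition}[Mobility]
For $m\in\Sigma$, the symmetric matrix $\M(m)$ and its dual norm are defined by
\begin{equation}\label{eq:M}
\xi\cdot\M(m)\xi=\inf_{F\text{ local}}\big(c([\xi]+\mathrm dF),[\xi]+\mathrm dF\big)_m,\qquad
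|f|_m^2=\sup_\xi\big\{2f\cdot\xi-\xi\cdot\M(m)\xi\big\}.
\end{equation}
\end{definition}

\subsection{Gradient system}

We use $\C^*(\zeta)=4\cosh(\zeta/2)-4$ and $\C(s|w)=\sup_\zeta\{s\zeta-w\C^*(\zeta)\}$. We set $\nabla\log\rho_i=0$ on $\{\rho_i=0\}$. The symbol $\iint$ denotes the integral over $(t,y)\in[0,T]\times\T^d$.

\begin{definition}[Energy, dissipation potential and slope]
For $\rho\in\mathcal P$, with $A_r,B_r$ evaluated at $\rho$, let
\begin{align*}
\cE(\rho)&=\int_{\T^d}\sum_i\rho_i\log\rho_i\dd y,\qquad\cH(\rho|\bar\rho)=\int_{\T^d}\sum_i\rho_i\log\frac{\rho_i}{\bar\rho_i}\dd y,\\
\cR(\rho,f,j)&=\int_{\T^d}\Big(\tfrac12|f|_\rho^2+\sum_r\C\big(j_r\big|\sqrt{A_rB_r}\big)\Big)\dd y,\\
\cS(\rho)&=\int_{\T^d}\Big(\tfrac12\nabla\log\rho\cdot\M(\rho)\nabla\log\rho+\sum_r2\big(\sqrt{A_r}-\sqrt{B_r}\big)^2\Big)\dd y.
\end{align*}
We set $\cS(\rho)=\infty$ unless $\sqrt{\rho_i}\in H^1(\T^d)$ for all $i$.
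\end{definition}

\begin{definition}[Continuity equation]
The set $\CE$ consists of the triples $(\rho,f,j)$ with $\rho\in C([0,T];\mathcal P)$ and $f,j\in L^1([0,T]\times\T^d)$ such that, for all smooth $\R^I$-valued $\psi$,
\[
\ell_\rho(\psi):=\Big[\int_{\T^d}\rho\cdot\psi\dd y\Big]_0^T-\iint\rho\cdot\partial_t\psi=\iint\Big(f\cdot\nabla\psi+\sum_rj_r\,\gamma^r\cdot\psi\Big).
\]
\end{definition}

\begin{definition}[Energy-dissipation functional and rate function]
For $(\rho,f,j)\in\CE$, let $\cD(\rho,f,j)=\int_0^T(\cR(\rho,f,j)+\cS(\rho))\dd t$ and
\[
\cL(\rho,f,j)=\cE(\rho(T))-\cE(\rho(0))+\cD(\rho,f,j)-\sum_r\omega_r\iint j_r.
\]
For $\rho\in\cX$, let
\begin{equation}\label{eq:I}
\cI(\rho)=\cH(\rho(0)|\rho^\ini)+\tfrac12\inf\big\{\cL(\rho,f,j):(\rho,f,j)\in\CE\big\},\qquad\inf\emptyset=\infty.
\end{equation}
\end{definition}

The last term in $\cL$ is the work of the chemical driving forces, and it vanishes if $k_r^+=k_r^-$ for all $r$. In that case, $\cL$ is the energy-dissipation functional of a gradient system driven by $\cE$.

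\section{Main results}\label{s:main}

\begin{assumption}[Assumptions on the data]\label{ass}
The set $E$ contains the canonical basis $e_1,\dots,e_d$. For all $e\in E$, $r\in R$ and $\eta$,
\[
c_e(\eta^{0,e})=c_e(\eta)>0,\qquad k_r^+,k_r^->0.
\]
The profile $\rho^\ini:\T^d\to\Sigma$ is continuous and all its components are positive.
\end{assumption}

\begin{remark}
The dimension, the number of species and the order of the reactions are arbitrary, and $R$ may be empty. Positivity of $c_e$ corresponds to the full connectivity assumption (K$'$) of \cite{Hei}. We do not treat vanishing exchange coefficients, one-way reactions or deterministic initial configurations.
\end{remark}

\begin{theorem}[Large deviation principle]\label{thm:LDP}
The functional $\cI:\cX\to[0,\infty]$ has compact sublevel sets. For every closed set $C\subset\cX$ and every open set $O\subset\cX$,
\[
\limsup_{N\to\infty}\frac1{N^d}\log P_N(\rho^N\in C)\le-\inf_C\cI,\qquad
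\liminf_{N\to\infty}\frac1{N^d}\log P_N(\rho^N\in O)\ge-\inf_O\cI.
\]
\end{theorem}

The next theorem identifies $\cI$ with the action of macroscopic fluctuation theory. It also provides the approximation needed for the lower bound. For $A,B\ge0$ let
\[
\mathsf h(s|A,B)=\sup_{z\in\R}\big\{sz-A(e^z-1)-B(e^{-z}-1)\big\}.
\]
This function is non-negative and vanishes exactly at $s=A-B$.

\begin{theorem}[Chain rule and density of smooth curves]\label{thm:chain}
Let $(\rho,f,j)\in\CE$ and $\int_0^T\cS(\rho)\dd t<\infty$. Then, in $[0,\infty]$,
\begin{equation}\label{eq:J}
\tfrac12\cL(\rho,f,j)=\cJ(\rho,f,j):=\iint\Big(\tfrac14\big|f+\M(\rho)\nabla\log\rho\big|_\rho^2+\sum_r\mathsf h(j_r|A_r,B_r)\Big).
\end{equation}
If this value is finite, there are smooth $(\rho^n,f^n,j^n)\in\CE$ with $\rho^n>0$ such that $\rho^n\to\rho$ in $\cX$, $\rho^n(0)\to\rho(0)$ in $L^1$, and $\cJ(\rho^n,f^n,j^n)\to\cJ(\rho,f,j)$.
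\end{theorem}

We call $\rho$ a \emph{weak solution} of \eqref{eq:pde} if $\sqrt{\rho_i}\in L^2(0,T;H^1(\T^d))$ for all $i$ and the triple $(\rho,-\M(\rho)\nabla\log\rho,(A_r-B_r)_r)$ belongs to $\CE$.

\begin{corollary}[Paths of zero cost]\label{cor:zero}
The set $\{\cI=0\}$ is non-empty and compact. It is exactly the set of weak solutions with $\rho(0)=\rho^\ini$. Thus $\rho^N$ lies outside a given neighbourhood of this set with exponentially small probability, while every neighbourhood of every such solution has probability $e^{-o(N^d)}$.
\end{corollary}

\begin{corollary}[Glauber--Kawasaki process]\label{cor:GK}
Let $I=\{0,1\}$, $E=\{e_1,\dots,e_d\}$ and $c_e=1$. Let the value at site $x$ flip at rate $\tau_x\lambda$, where $\lambda$ is any positive local function. Put $b(u)=\int(1-\eta_0)\lambda\dd\nu_{(1-u,u)}$ and $d(u)=\int\eta_0\lambda\dd\nu_{(1-u,u)}$. Then $u^N=\rho_1^N$ satisfies the large deviation principle with rate function
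\[
\cH(\rho(0)|\rho^\ini)+\sup_\varphi\Big\{\ell_u(\varphi)+\iint\Big(\nabla u\cdot\nabla\varphi-u(1-u)|\nabla\varphi|^2-b(u)(e^\varphi-1)-d(u)(e^{-\varphi}-1)\Big)\Big\}
\]
for weakly continuous paths $\rho=(1-u,u)$ with $\iint|\nabla u|^2/(u(1-u))<\infty$, and $\infty$ otherwise.
\end{corollary}

Finally, we turn to the mobility \eqref{eq:MK}, with all $K_{i\ib}>0$ and $k_r^\pm=\kappa_r$. Let $\cI^K$ be defined by \eqref{eq:I} with $\M^K$ in place of $\M$. The corresponding functional $\cL$ is that of \cite{Hei} with total density one, minimized over the pair fluxes $f_{i\ib}$ with $f_i=\sum_\ib(f_{i\ib}-f_{\ib i})$. (Our sign convention for $\gamma^r$ is the opposite one.)

Let $E_0=\{e_1,\dots,e_d\}$. For $L\ge2$, let $E_L\supset E_0$ contain exactly one of $z,-z$ for each $z\in\Z^d$ with $0<|z|_\infty\le L$. Define $p_L>0$ by $p_L\sum_{e\in E_L}e\otimes e=\mathrm{Id}$. Let $\M^L$ and $\cI^L$ belong to the data $E=E_L$ and $c_e=2p_LK_{\eta_0\eta_e}$.

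\begin{theorem}[Long-range exchanges]\label{thm:range}
\begin{enumerate}
\item[(i)] We have $\M^0=\M^K$ if and only if all $K_{i\ib}$ with $i\ne\ib$ are equal.
\item[(ii)] There is $C=C(d,K)$ such that $(1-CL^{-d})\M^K\le\M^L\le\M^K$ on $\Sigma$ for $L\ge2$. For large $L$, the functionals $\cI^L$ and $\cI^K$ are finite on the same set, and on this set $|\cI^L-\cI^K|\le CL^{-d}(1+\cI^K)$.
\end{enumerate}
\end{theorem}

\section{Duality for the mobility}\label{s:mob}

Formula \eqref{eq:M} approximates $\M$ from above by local objects. We also need such an approximation from below. A local form $g$ is called \emph{solenoidal} if there are local functions $h=(h_1,\dots,h_d)$ with
\begin{equation}\label{eq:sol}
\sum_{e\in E}g_e=\sum_{l=1}^d(\tau_{e_l}h_l-h_l).
\end{equation}
Every finite sum of terms $\tau_xu-\tau_zu$ with local $u$ can be written like the right-hand side. Note that \eqref{eq:sol} does not involve $m$.

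The \emph{mean flux} $\mathsf f(g,m)\in(\R^d)^I$ is defined by $\xi\cdot\mathsf f(g,m)=(g,[\xi])_m$. It is a polynomial in $m$. For $\theta\in\R^I$ we write $(\theta\star m)_i=m_ie^{\theta_i}/\sum_\ib m_\ib e^{\theta_\ib}$.

\begin{lemma}[Integration by parts]\label{lem:parts}
Let $g$ be solenoidal, $F$ local and $m\in\Sigma$. Then
\[
(g,\mathrm dF)_m=0,\qquad\mathsf f_i(g,m)=-\partial_{\theta_i}\big|_{\theta=0}\tilde h(\theta\star m).
\]
\end{lemma}
\begin{proof}
For local $U$, antisymmetry and \eqref{eq:sol} give
\[
\frac12\sum_e\int g_e\big(U(\eta^{0,e})-U(\eta)\big)\dd\nu_m=-\sum_l\int h_l\,(\tau_{-e_l}U-U)\dd\nu_m.
\]
Let $\Lambda$ be a large box. For $U=\sum_{x\in\Lambda}\tau_x(F-\tilde F(m))$, the left side is $(g,\mathrm dF)_m$. The right side vanishes, because $\tau_{-e_l}U-U$ is centred and independent of $h_l$.

Next take $U=\sum_{x\in\Lambda}(\xi_{\eta_x}-\bar\xi)\cdot x$, where $\bar\xi=\sum_im_i\xi_i$. The left side is $(g,[\xi])_m$. Up to centred terms independent of $h_l$, we have $\tau_{-e_l}U-U=\sum_{x\in\Lambda}(\xi_{\eta_x}-\bar\xi)\cdot e_l$. The integral of $h_l$ against this sum is the derivative of $\tilde h_l(\theta\star m)$ at $\theta=0$ in the direction $(\xi_i\cdot e_l)_i$.
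\end{proof}

For $\zeta\in(\R^d)^I$, let $g^\zeta_e=[\zeta]_e$ if $e$ is a canonical basis vector, and $g_e^\zeta=0$ otherwise. This form is solenoidal with $h=-\zeta_{\eta_0}$, and
\begin{equation}\label{eq:gz}
\mathsf f_i(g^\zeta,m)=m_i(\zeta_i-\bar\zeta),\qquad(g^\zeta,g^\zeta)_m=\sum_im_i|\zeta_i-\bar\zeta|^2.
\end{equation}
Taking $F=0$ in \eqref{eq:M} bounds $\M$ from above. The Cauchy--Schwarz inequality for $(g^\xi,[\xi]+\mathrm dF)_m$ bounds it from below. Hence, with constants independent of $m$,
\begin{equation}\label{eq:bounds}
\xi\cdot\M(m)\xi\asymp\sum_im_i|\xi_i-\bar\xi|^2,\qquad|f|_m^2\asymp\sum_i\frac{|f_i|^2}{m_i}\quad\text{if }\sum_if_i=0,
\end{equation}
and $|f|_m=\infty$ if $\sum_if_i\ne0$.

\begin{lemma}[Orthogonal decomposition]\label{lem:hodge}
Let $m\in\Sigma$. A form $w\in L^2(\nu_m)$ that is orthogonal to all $\mathrm dF$ and to all solenoidal forms vanishes $\nu_m$-almost everywhere.
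\end{lemma}
\begin{proof}
Solenoidal forms for the alphabet $\operatorname{supp}m$ extend to $I$ by applying a retraction $I\to\operatorname{supp}m$ at every site. So we may assume $m>0$.

\emph{Step 1: Expansion.} Let $\phi_0=1,\phi_1,\dots,\phi_{|I|-1}$ be an orthonormal basis of $L^2(m)$. The products $\Phi_\sigma=\prod_x\phi_{\sigma_x}(\eta_x)$, with $\sigma$ finitely supported, form an orthonormal basis of $L^2(\nu_m)$. For a bond $b=(x,e)$, write $\sigma^b=\sigma^{x,x+e}$ and
\[
W(\sigma,b)=\int(\tau_xw_e)\,\Phi_\sigma\dd\nu_m.
\]
The function $W$ is invariant under joint translations, and $W(\sigma^b,b)=-W(\sigma,b)$. In particular, $W(\sigma,b)=0$ unless $b$ meets the support of $\sigma$. Moreover,
\begin{equation}\label{eq:divfree}
\sum_bW(\sigma,b)=-(w,\mathrm d\Phi_\sigma)_m=0.
\end{equation}

Let $g^{\sigma,b}$ be the form with $e$-component $\tau_{-x}(\Phi_\sigma-\Phi_{\sigma^b})$ and all other components zero. Then $(g^{\sigma,b},w)_m=W(\sigma,b)$. Consider a finite chain $\sigma_{n+1}=\sigma_n^{b_n}$ that ends in a translate of its starting point. The sum of the forms $g^{\sigma_n,b_n}$ is solenoidal, since its components telescope up to translations. Hence
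\begin{equation}\label{eq:curlfree}
\sum_nW(\sigma_n,b_n)=0.
\end{equation}

\emph{Step 2: A harmonic function.} Fix $k\ge1$ and non-zero labels $s_1,\dots,s_k$. Let $\mathsf G$ be the graph whose vertices are the $k$-tuples of distinct points of $\Z^d$, modulo translations. Each bond meeting a tuple gives an edge, which leads to the image of the tuple under the exchange. This graph is connected and has bounded degree.

Placing the label $s_n$ at the $n$-th point turns a tuple into some $\sigma$, and turns $W$ into an antisymmetric function on the edges of $\mathsf G$. By Parseval's identity, its squared $\ell^2$-norm is at most $k!\sum_e\|w_e\|^2$. By \eqref{eq:curlfree} and \eqref{eq:divfree}, it is the gradient $\nabla u$ of a harmonic function $u$ on $\mathsf G$. It remains to show $\nabla u=0$. For $k=1$ there is only one vertex, so let $k\ge2$.

\emph{Step 3: Comparison with a lattice.} The map $(x_1,\dots,x_k)\mapsto(x_2-x_1,\dots,x_k-x_1)$ identifies the vertices with a subset of $\Z^{d(k-1)}$. Every lattice point lies within bounded distance of this subset, and the edges have bounded Euclidean length. Conversely, vertices at bounded Euclidean distance have bounded graph distance, because the transposition of two sites at distance $n$ is a product of $O(n)$ nearest-neighbour exchanges.

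Therefore the nearest-point extension $\bar u$ of $u$ has finite Dirichlet energy on $\Z^{d(k-1)}$, and restriction to $\mathsf G$ is bounded for the Dirichlet energies. On the lattice, $\nabla\bar u$ is an $\ell^2$-limit of gradients of finitely supported functions. Indeed, its component orthogonal to these gradients is free of curl and divergence, so its entries are harmonic $\ell^2$-functions and vanish. By restriction, $\nabla u$ is a limit of gradients of finitely supported functions on $\mathsf G$. Since $u$ is harmonic, $\nabla u$ is also orthogonal to them. Thus $\nabla u=0$.
\end{proof}

\begin{proposition}[Dual formulas]\label{prop:dual}
For all $m\in\Sigma$, with $g$ ranging over solenoidal forms,
\begin{equation}\label{eq:dual}
\xi\cdot\M(m)\xi=\sup_g\big\{2(g,[\xi])_m-(g,g/c)_m\big\},\qquad|f|_m^2=\inf\big\{(g,g/c)_m:\mathsf f(g,m)=f\big\}.
\end{equation}
The map $\M$ is continuous on $\Sigma$. If $|f|_m<\infty$ and $m^{(\sigma)}=(1-\sigma)m+\sigma/|I|$, then $|f|_{m^{(\sigma)}}\to|f|_m$ as $\sigma\downarrow0$.
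\end{proposition}
\begin{proof}
Lemma~\ref{lem:parts} and Young's inequality give ``$\ge$'' in the first formula, and hence ``$\le$'' in the second. Let $w$ be the minimizer for \eqref{eq:M} in the closure of $\{[\xi]+\mathrm dF\}$. Then $g_*=cw$ is orthogonal to all $\mathrm dF$. By Lemma~\ref{lem:hodge} it is an $L^2$-limit of solenoidal forms. Its mean flux is $\M(m)\xi$, and $(g_*,g_*/c)_m=\xi\cdot\M(m)\xi$. This proves the first formula.

If $|f|_m<\infty$, then $f=\M(m)\xi$ and $|f|_m^2=\xi\cdot\M(m)\xi$ for some $\xi$. Approximating $g_*$, and correcting the mean flux with \eqref{eq:gz}, proves the second formula.

By \eqref{eq:M} and \eqref{eq:dual}, $\xi\cdot\M(m)\xi$ is both an infimum and a supremum of polynomials in $m$. So it is continuous, and $|f|_m$ is lower semicontinuous in $m$. Finally, if $\mathsf f(g,m)=f$, then $\mathsf f(g,m^{(\sigma)})=f+O(\sigma)$. By \eqref{eq:bounds} and \eqref{eq:dual},
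\[
|f|_{m^{(\sigma)}}\le(g,g/c)_{m^{(\sigma)}}^{1/2}+O(\sqrt\sigma).
\]
This gives the missing upper limit.
\end{proof}

A \emph{field} of local functions, or of solenoidal forms, is a finite sum $u(t,y)=\sum_n\chi_n(t,y)u^n$ with smooth $\chi_n$ and fixed $u^n$ of that type. On the lattice we write $u_x=\tau_xu(t,x/N)$ and $g_{x,e}=\tau_xg_e(t,x/N)$. For a solenoidal field $g=\sum_n\chi_ng^n$, summation by parts in \eqref{eq:sol} gives, uniformly in $t$ and $\eta$,
\begin{equation}\label{eq:sbp}
-N\sum_{x,e}g_{x,e}=\sum_x\sum_n\nabla\chi_n(t,x/N)\cdot\tau_xh^n+O(N^{d-1}).
\end{equation}

\begin{remark}[Optimizing over fields]\label{rem:fields}
Let $\rho(t,y)\in\Sigma$ and $\xi(t,y)$ be measurable, with $\iint\sum_i\rho_i|\xi_i|^2<\infty$. Then the first formulas in \eqref{eq:M} and \eqref{eq:dual} remain true after integration over $(t,y)$, with $F$ and $g$ ranging over fields. Indeed, the pointwise optimization can be restricted to a countable family that starts with $0$. Choose at each point the best of its first $n$ members, and use monotone convergence as $n\to\infty$. For fixed $n$, replace the resulting indicator coefficients by smooth functions that converge boundedly almost everywhere.
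\end{remark}

\section{Compactness}\label{s:comp}

We call a sequence of path laws $Q_N$ \emph{admissible} if $\rH(Q_N|P_N)\le CN^d$ and, for each $N$, the marginals $q_t=q_t^N$ are Lipschitz in time. The Lipschitz property holds whenever $Q_N$ is $P_N$ conditioned on an event of positive probability. All statements below apply equally to subsequences. Let
\[
\mathsf D_N(q)=\frac{N^2}2\sum_{x,e}\sum_\eta c_{x,e}\Big(\sqrt{q(\eta^{x,x+e})}-\sqrt{q(\eta)}\Big)^2.
\]
For $G=0$, the exchanges contribute $\int_0^T\mathsf D_N(q_t)\dd t$ to \eqref{eq:EDI}, and all other terms are bounded below by $-CN^d$. So every admissible sequence satisfies
\begin{equation}\label{eq:dir}
\int_0^T\mathsf D_N(q_t)\dd t\le CN^d.
\end{equation}

\begin{proposition}[Tightness]\label{prop:tight}
If $Q_N$ is admissible, the laws of $\rho^N$ under $Q_N$ are tight in $\cX$. Their limit points are concentrated on continuous paths.
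\end{proposition}
\begin{proof}
We use the forward-backward martingale argument of \cite{LZ}. Let $P_N^0$ be the process with $k_r^\pm=1$ and uniform initial law, which is stationary and reversible. For smooth $\varphi$ and $\lambda>0$, put $U=\lambda\sum_x\varphi_{\eta_x}(x/N)$. Write $\delta U$ for its increment in a jump. Then
\[
e^{\mp U}\mathsf Le^{\pm U}=\pm\sum\mathsf r\sinh\delta U+\sum\mathsf r(\cosh\delta U-1),
\]
and the last sum lies in $[0,C_\lambda N^d]$.

On an interval $[s,s+\delta]$, let $Y_t=\int_s^t\sum\mathsf r\sinh\delta U$. Apply Doob's inequality to the exponential martingales of $\pm U$, for the process and for its time reversal. Outside an event of probability $4e^{-aN^d}$, both
\[
|U(\eta(t))-U(\eta(s))-Y_t|\qquad\text{and}\qquad|U(\eta(t))-U(\eta(s+\delta))-Y_{s+\delta}+Y_t|
\]
are at most $(a+C_\lambda\delta)N^d$ for all $t$ in the interval. Eliminating $Y$ gives $|U(\eta(t))-U(\eta(s))|\le\frac32(a+C_\lambda\delta)N^d$. Choose first $a$, then $\lambda$, then $\delta$. For every $\eps>0$ we obtain
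\[
\lim_{\delta\to0}\limsup_{N\to\infty}\frac1{N^d}\log P_N^0\Big(\sup_{|t-s|\le\delta}\Big|\int_{\T^d}\varphi\cdot(\rho^N(t)-\rho^N(s))\dd y\Big|>\eps\Big)=-\infty.
\]

The number of reactive jumps is dominated by a Poisson variable of mean $CN^d$. Hence $\mathrm dP_N/\mathrm dP_N^0$ has second moment at most $e^{CN^d}$, and the same limit holds for $P_N$. Now use
\begin{equation}\label{eq:entineq}
Q_N(S)\log\frac1{P_N(S)}\le\rH(Q_N|P_N)+\log2,
\end{equation}
valid for every event $S$. It shows that $\rho^N$ is asymptotically equicontinuous in $Q_N$-probability. Since $\mathcal P$ is compact, the claim follows.
\end{proof}

\begin{proposition}[Local equilibrium and entropy]\label{prop:loc}
Let $Q_N$ be admissible, and let the law of $\rho^N$ converge to $Q$. Then, for every field $u$ of local functions and every $t\in[0,T]$,
\begin{align}
\lim_{N\to\infty}\int_0^t\frac1{N^d}\sum_x\av{u_x}_{q_s}\dd s&=\int_\cX\int_0^t\!\!\int_{\T^d}\tilde u(s,y;\bar\rho(s,y))\dd y\dd s\,Q(\mathrm d\bar\rho),\label{eq:loc}\\
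\liminf_{N\to\infty}N^{-d}\Ent(q_t)&\ge\int_\cX\cE(\bar\rho(t))\,Q(\mathrm d\bar\rho).\label{eq:ent}
\end{align}
\end{proposition}
\begin{proof}
For \eqref{eq:loc} we use the moving particle argument (cf.\ \cite{KOV,KL}). By linearity, it suffices to treat a smooth multiple of $v=\prod_{l=1}^k\mathbf 1\{\eta_{z_l}=i_l\}$ with distinct sites $z_l$.

Let $z_1',\dots,z_k'$ be points of $[-\eps N,\eps N]^d$, distinct from each other and from the $z_l$. Let $v'$ be the same product with these sites. It arises from $v$ by at most $C\eps N$ nearest-neighbour exchanges across bonds $b_n$. Exchanges preserve the counting measure, and $\|q-q'\|_{\ell^1}\le2\|\sqrt q-\sqrt{q'}\|_{\ell^2}$ for probability vectors. Therefore
\[
\sum_x\big|\av{\tau_xv-\tau_xv'}_q\big|\le2\sum_n\sum_x\big\|\sqrt{q(\cdot^{\,x+b_n})}-\sqrt q\big\|_{\ell^2}\le C\eps N^{d/2}\mathsf D_N(q)^{1/2}.
\]
By \eqref{eq:dir}, replacing $v$ by $v'$ changes the left side of \eqref{eq:loc} by at most $C\eps$.

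The average of $\tau_xv'$ over the $z_l'$ equals $\tilde v(\rho^N*\chi_\eps(x/N))+o(1)$, where $\chi_\eps$ is the normalized indicator of $[-\eps,\eps]^d$. This gives a bounded continuous functional of $\rho^N$. Let $N\to\infty$ and then $\eps\to0$.

For \eqref{eq:ent}, divide $\T^d$ into $n^d$ cubes and let $\Pi_n$ be the averaging over cubes. The vector of particle numbers in the cubes takes $e^{o(N^d)}$ values. By the multinomial bound, each value is realized by at most $\exp(-N^d\cE(\Pi_n\rho^N)+o(N^d))$ configurations. So $N^{-d}\Ent(q_t)\ge\av{\cE(\Pi_n\rho^N)}_{q_t}-o(1)$. Let $N\to\infty$ and then $n\to\infty$.
\end{proof}

\section{Lower limit inequality}\label{s:liminf}

We first record how the fluxes are recovered by duality.

\begin{lemma}[Existence of fluxes]\label{lem:flux}
Let $\rho\in C([0,T];\mathcal P)$. Let $\Psi(t,y,\cdot)$ be a measurable family of convex functions on $(\R^d)^I\times\R^R$. Assume that the supremum of $|\Psi|$ over each ball is integrable in $(t,y)$. Then
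\[
\sup_\psi\Big\{\ell_\rho(\psi)-\iint\Psi\big(\nabla\psi,(\gamma^r\cdot\psi)_r\big)\Big\}=\inf\Big\{\iint\Psi^*(f,j):(\rho,f,j)\in\CE\Big\},
\]
and the infimum is attained if it is finite.
\end{lemma}
\begin{proof}
Fenchel's inequality gives ``$\le$''. Let the supremum be $s<\infty$. Then $\ell_\rho(\psi)$ depends only on $(\nabla\psi,(\gamma^r\cdot\psi)_r)$, and as a linear functional of this pair it is dominated by $s+\iint\Psi$. By the Hahn--Banach theorem, it extends to all continuous pairs with the same bound. The extension is a measure $(f,j)$. The bound on $\Psi$ forces this measure to be absolutely continuous, and pointwise optimization gives $\iint\Psi^*(f,j)\le s$.
\end{proof}

\begin{proposition}[Liminf inequality]\label{prop:liminf}
Let $Q_N$ be admissible, and let $\rho^N$ converge in $Q_N$-probability to a deterministic path $\rho$. Then $\liminf_{N\to\infty}N^{-d}\rH(Q_N|P_N)\ge\cI(\rho)$.
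\end{proposition}
\begin{proof}
The path $\rho$ is continuous by Proposition~\ref{prop:tight}. For a given exchange we abbreviate $q=q(\eta)$ and $q'=q(\eta^{x,x+e})$.

\emph{Step 1: The slope.} Let $g=\sum_n\chi_ng^n$ be a solenoidal field. Young's inequality gives
\[
N^2c_{x,e}(\sqrt{q'}-\sqrt q)^2\ge Ng_{x,e}(q'-q)-\frac{g_{x,e}^2}{2c_{x,e}}(q+q').
\]
Summing and using antisymmetry, we get
\[
\mathsf D_N(q)\ge-N\sum_{x,e}\av{g_{x,e}}_q-\frac12\sum_{x,e}\av{g_{x,e}^2/c_{x,e}}_q.
\]
By \eqref{eq:sbp} and \eqref{eq:loc},
\begin{equation}\label{eq:slope1}
D:=\liminf_{N\to\infty}\frac1{N^d}\int_0^T\mathsf D_N(q_t)\dd t\ge\iint\Big(\sum_n\nabla\chi_n\cdot\tilde h^n(\rho)-(g,g/c)_\rho\Big).
\end{equation}
Here $D<\infty$ by \eqref{eq:dir}.

First take $g=g^{\zeta(t,y)}$ with smooth $\zeta$. This gives $-\iint\sum_i\rho_i\dv\zeta_i\le D+C\iint\sum_i\rho_i|\zeta_i|^2$. Hence $\nabla\rho_i=\rho_i\xi_i$ with $\iint\sum_i\rho_i|\xi_i|^2<\infty$. In other words, $\sqrt{\rho_i}\in L^2(0,T;H^1)$ and $\xi=\nabla\log\rho$.

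Since $\sum_i\rho_i\xi_i=0$, the chain rule for Sobolev functions and Lemma~\ref{lem:parts} give $-\dv\tilde h^n(\rho)=(g^n,[\xi])_\rho$. So the right side of \eqref{eq:slope1} equals $\iint((g,[\xi])_\rho-(g,g/c)_\rho)$. By Remark~\ref{rem:fields},
\begin{equation}\label{eq:slope2}
D\ge\frac14\iint\nabla\log\rho\cdot\M(\rho)\nabla\log\rho.
\end{equation}

\emph{Step 2: The exchanges.} Let $\psi$ be smooth and let $F$ be a field of local functions. In \eqref{eq:EDI} we take
\[
G_t(\eta)=\frac12\sum_x\Big(\psi_{\eta_x}(t,x/N)+\frac1NF_x\Big).
\]
After division by $N^d$, the terms linear in $G$ converge to $\frac12\ell_\rho(\psi)$. An exchange changes $G$ by $\vartheta=w_{x,e}/(2N)+O(N^{-2})$, where $w=[\nabla\psi]+\mathrm dF$. We have
\[
\sum_\eta c_{x,e}\big(q-\sqrt{qq'}e^\vartheta\big)=\sum_\eta c_{x,e}\Big(\tfrac12(\sqrt{q'}-\sqrt q)^2-\sqrt{qq'}(\cosh\vartheta-1)\Big),
\]
and $\sqrt{qq'}\le\frac12(q+q')$. So the exchanges contribute at least
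\[
\mathsf D_N(q)-\frac18\sum_{x,e}\av{c_{x,e}w_{x,e}^2}_q-O(N^{d-1}).
\]
By \eqref{eq:loc}, the lower limit of their normalized time integral is at least $D-\frac14\iint(cw,w)_\rho$.

\emph{Step 3: The reactions.} The forward reaction $r$ at $x$ changes $G$ by $\vartheta+O(1/N)$, where $\vartheta=\frac12\gamma^r\cdot\psi(t,x/N)$. Let $\pi^{\mathsf a},\pi^{\mathsf b}$ be the $q_t$-probabilities of the two patterns at $x$. By the Cauchy--Schwarz inequality, this reaction and its reverse contribute at least
\[
k_r^+\pi^{\mathsf a}+k_r^-\pi^{\mathsf b}-\sqrt{\pi^{\mathsf a}\pi^{\mathsf b}}\,\big(k_r^+e^\vartheta+k_r^-e^{-\vartheta}\big)-O(1/N).
\]
This expression is convex in $(\pi^{\mathsf a},\pi^{\mathsf b})$. By \eqref{eq:loc}, these functions of $(t,x/N)$ converge weakly to $(\rho^{\alpha^r},\rho^{\beta^r})$. So the lower limit of the normalized contribution is at least
\[
\iint\Big(\big(\sqrt{A_r}-\sqrt{B_r}\big)^2-\tfrac12\sqrt{A_rB_r}\,\C^*(\gamma^r\cdot\psi+\omega_r)\Big).
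\]

\emph{Step 4: Conclusion.} By \eqref{eq:ent}, the first three terms in \eqref{eq:EDI} contribute at least $\cH(\rho(0)|\rho^\ini)+\frac12\cE(\rho(T))-\frac12\cE(\rho(0))$. We add all contributions, use \eqref{eq:slope2}, and optimize over $F$ by Remark~\ref{rem:fields}. This gives
\begin{align*}
2\liminf_{N\to\infty}\frac{\rH(Q_N|P_N)}{N^d}\ge{}&2\cH(\rho(0)|\rho^\ini)+\cE(\rho(T))-\cE(\rho(0))+\int_0^T\cS(\rho)\dd t\\
&+\ell_\rho(\psi)-\iint\Big(\tfrac12\nabla\psi\cdot\M(\rho)\nabla\psi+\sum_r\sqrt{A_rB_r}\,\C^*(\gamma^r\cdot\psi+\omega_r)\Big).
\end{align*}
By Lemma~\ref{lem:flux}, the supremum of the last line over $\psi$ equals the infimum of $\int_0^T\cR\dd t-\sum_r\omega_r\iint j_r$ over $\CE$.
\end{proof}

\section{Limit chain rule}\label{s:chain}

We use three elementary facts about $\mathsf h$. With $h(s|A)=s\log(s/A)-s+A$, convex duality gives
\begin{equation}\label{eq:hmin}
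\mathsf h(s|A,B)=\min\big\{h(s^+|A)+h(s^-|B):s^\pm\ge0,\ s^+-s^-=s\big\}.
\end{equation}
Next, $\C(s|w)=2\mathsf h(s|w,w)$. Finally, for $A,B>0$, a shift of the variable $z$ gives
\begin{equation}\label{eq:hC}
\mathsf h(s|A,B)=\tfrac12\C\big(s\big|\sqrt{AB}\big)+\big(\sqrt A-\sqrt B\big)^2+\tfrac s2\log(B/A).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:chain}]
We may assume that one side of \eqref{eq:J} is finite. By \eqref{eq:bounds} and the boundedness of $A_r,B_r$, we then have $\sum_if_i=0$ and
\[
\iint\Big(\sum_i\frac{|f_i|^2+|\nabla\rho_i|^2}{\rho_i}+|j|\log(1+|j|)\Big)<\infty.
\]

\emph{Step 1: Smooth positive curves.} In this case
\[
\cE(\rho(T))-\cE(\rho(0))=\iint\Big(f\cdot\nabla\log\rho+\sum_rj_r\gamma^r\cdot\log\rho\Big).
\]
Since $\gamma^r\cdot\log\rho-\omega_r=\log(B_r/A_r)$, identity \eqref{eq:J} follows from \eqref{eq:hC} and from expanding the square.

\emph{Step 2: Curves bounded away from zero.} First mollify the triple in space. Then extend $\rho$ constantly in time, extend the fluxes by zero, and mollify in time. Both operations preserve $\CE$ and the lower bound on $\rho$.

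In each of the two limits, $\rho$ converges in measure, in $\cX$, and in $L^1$ at $t=0$ and $t=T$. The pair $(\nabla\rho,f)$ converges in $L^2$. The flux $j$ converges in $L^1$, and $|j|\log(1+|j|)$ remains uniformly integrable by Jensen's inequality. By Proposition~\ref{prop:dual} and \eqref{eq:bounds}, all integrands in $\cL$ and $\cJ$ are continuous functions of $(\rho,\nabla\rho,f,j)$, bounded by
\[
C\big(1+|\nabla\rho|^2+|f|^2+|j|\log(1+|j|)\big).
\]
Vitali's theorem gives the convergence of $\cL$ and $\cJ$. So the theorem holds for such curves.

\emph{Step 3: Removing the lower bound.} Let $\rho^{(\sigma)}=(1-\sigma)\rho+\sigma/|I|$ and $(f^{(\sigma)},j^{(\sigma)})=(1-\sigma)(f,j)$. Step 2 applies to this triple. It remains to show that $\cL$ and $\cJ$ converge as $\sigma\downarrow0$. The energies and the terms $(\sqrt{A_r}-\sqrt{B_r})^2$ and $\omega_rj_r$ clearly converge.

We have $\nabla\log\rho^{(\sigma)}\to\nabla\log\rho$ almost everywhere, and
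\[
\frac{|f_i^{(\sigma)}|^2+|\nabla\rho_i^{(\sigma)}|^2}{\rho_i^{(\sigma)}}\le\frac{|f_i|^2+|\nabla\rho_i|^2}{\rho_i}.
\]
So the diffusive terms converge by Proposition~\ref{prop:dual}, \eqref{eq:bounds} and dominated convergence.

Let $A$ be one of $A_r$, $B_r$, $\sqrt{A_rB_r}$, and let $p=\max_r|\Lambda_r|$. Its value $A^{(\sigma)}$ at $\rho^{(\sigma)}$ satisfies $A^{(\sigma)}\ge(1-\sigma)^pA$, and $A^{(\sigma)}\to A$ uniformly. Since $A$ is bounded, $s\le C(1+h(s|A))$ for $s\ge0$. Hence, uniformly in $s\ge0$ and $(t,y)$,
\[
h\big((1-\sigma)s\big|A^{(\sigma)}\big)\le h(s|A)+o(1)\big(1+h(s|A)\big).
\]
By \eqref{eq:hmin}, the same type of bound holds for the integrands $\mathsf h$ and $\C$. They are also lower semicontinuous. With Fatou's lemma, their integrals therefore converge in $[0,\infty]$. This proves \eqref{eq:J}, and a diagonal argument gives the smooth approximations.
\end{proof}

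\section{Recovery sequences}\label{s:rec}

\begin{proposition}[Recovery of smooth curves]\label{prop:rec}
Let $(\rho,f,j)\in\CE$ be smooth, with $\rho>0$ and $\sum_if_i=0$, and let $\eps>0$. There is an admissible sequence $Q_N$ under which $\rho^N\to\rho$ in probability and
\[
\limsup_{N\to\infty}N^{-d}\rH(Q_N|P_N)\le\cH(\rho(0)|\rho^\ini)+\cJ(\rho,f,j)+\eps T.
\]
\end{proposition}
\begin{proof}
\emph{Step 1: The modified process.} Let $\xi=\nabla\log\rho$. We choose a field $F$ of local functions and a solenoidal field $g=\sum_n\chi_ng^n$ such that, with $w=[\xi]+\mathrm dF$, at every $(t,y)$
\begin{equation}\label{eq:choice}
\mathsf f(g,\rho)=f,\qquad(cw,w)_\rho\le\xi\cdot\M(\rho)\xi+\eps,\qquad(g,g/c)_\rho\le|f|_\rho^2+\eps.
\end{equation}
At a single point this is possible, with $\eps/2$, by \eqref{eq:M} and \eqref{eq:dual}. By continuity, the choice still works in a neighbourhood, once the mean flux is corrected by a smooth $g^{\zeta(t,y)}$. Since the conditions are convex in $(F,g)$, a partition of unity gives global fields.

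Define the unnormalized weight
\[
\mu_t(\eta)=\exp\sum_x\Big(\log\rho_{\eta_x}(t,x/N)+\frac1NF_x\Big).
\]
An exchange changes $\log\mu_t$ by $w_{x,e}/N+O(N^{-2})$. Let $z_r(t,y)$ be the smooth solution of $A_re^{z_r}-B_re^{-z_r}=j_r$. Let $Q_N$ be the law of the chain with initial law $\bigotimes_x\rho(0,x/N)$, reaction rates $k_r^\pm e^{\pm z_r(t,x/N)}$, and exchange rates
\[
N^2c_{x,e}\sqrt{\frac{\mu_t(\eta^{x,x+e})}{\mu_t(\eta)}}\,\exp\Big(\frac{g_{x,e}}{2Nc_{x,e}}\Big).
\]

A transition whose rate is changed from $\mathsf r$ to $\hat{\mathsf r}$ contributes at most $\int_0^T\av{h(\hat{\mathsf r}|\mathsf r)}_{q_t}\dd t$ to $\rH(Q_N|P_N)$. For an exchange,
\begin{equation}\label{eq:cost}
h(\hat{\mathsf r}|\mathsf r)=\tfrac18c_{x,e}\big(w_{x,e}+g_{x,e}/c_{x,e}\big)^2+O(1/N).
\end{equation}
Each reaction contributes a bounded amount, and the initial law contributes $N^d\cH(\rho(0)|\rho^\ini)+o(N^d)$. So $Q_N$ is admissible.

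\emph{Step 2: The error in the forward equation.} We compute $V$ from \eqref{eq:V}. An exchange contributes
\[
-2N^2c_{x,e}\sqrt{\frac{\mu_t(\eta^{x,x+e})}{\mu_t(\eta)}}\sinh\frac{g_{x,e}}{2Nc_{x,e}}=-Ng_{x,e}-\tfrac12g_{x,e}w_{x,e}+O(1/N).
\]
The terms of order $N$ cancel by \eqref{eq:sbp}. Including the reactions and the time derivative, we find $V=\sum_xv_x+O(N^{d-1})$ with the field
\[
v=\sum_n\nabla\chi_n\cdot h^n-\frac12\sum_eg_ew_e+\sum_rj_r\Big(\frac{\mathbf 1_{\mathsf b^r}}{\rho^{\beta^r}}-\frac{\mathbf 1_{\mathsf a^r}}{\rho^{\alpha^r}}\Big)-\partial_t\log\rho_{\eta_0}.
\]
Here $\mathbf 1_{\mathsf a^r}$ indicates that $\eta$ shows the pattern $\mathsf a^r$ on $\Lambda_r$.

We evaluate $\tilde v$ at $m=\theta\star\rho(t,y)$, for constant $\theta\in\R^I$. Lemma~\ref{lem:parts} gives $(g,w)_m=(g,[\xi])_m$ and $-(g^n,[\xi])_m=\dv\tilde h^n(\theta\star\rho)$. So the first two terms of $\tilde v$ add up to $\dv Z(\theta)$, where
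\[
Z(\theta)=\sum_n\chi_n\tilde h^n(\theta\star\rho).
\]
By Lemma~\ref{lem:parts} and \eqref{eq:choice}, $\partial_{\theta_i}Z(0)=-f_i$. The last two terms of $\tilde v$ vanish at $\theta=0$, and their $\theta$-gradient there is $\sum_rj_r\gamma^r-\partial_t\rho$. The $\theta$-gradient of $\tilde v$ at zero is therefore
\[
-\dv f+\sum_rj_r\gamma^r-\partial_t\rho=0.
\]
Thus the polynomial $m\mapsto\tilde v(t,y;m)$ on $\Sigma$ has a critical point at $m=\rho(t,y)$, and
\begin{equation}\label{eq:quad}
\tilde v(t,y;m)\le\dv Z(0)+C|m-\rho(t,y)|^2\qquad\text{for all }m\in\Sigma.
\end{equation}

\emph{Step 3: Law of large numbers.} By Proposition~\ref{prop:tight}, the laws of $\rho^N$ converge to some $Q$ along a subsequence. Put $X(t)=\int_\cX\|\bar\rho(t)-\rho(t)\|_{L^2}^2\,Q(\mathrm d\bar\rho)$. At time zero, $\av{\log(q_0/\mu_0)}_{q_0}=O(N^{d-1})$. We apply \eqref{eq:ent} and Pinsker's inequality on one side, and Lemma~\ref{lem:yau}, \eqref{eq:loc} and \eqref{eq:quad} on the other. The divergence in \eqref{eq:quad} integrates to zero, so
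\[
\tfrac12X(t)\le\liminf_{N\to\infty}N^{-d}\av{\log(q_t/\mu_t)}_{q_t}\le C\int_0^tX(s)\dd s.
\]
Gronwall's lemma gives $X=0$. Hence $Q=\delta_\rho$, and the whole sequence converges.

\emph{Step 4: The cost.} By \eqref{eq:loc} and \eqref{eq:cost}, the normalized cost of the exchanges converges to
\[
\frac14\iint\big((cw,w)_\rho+(g,g/c)_\rho+2f\cdot\xi\big)\le\frac14\iint|f+\M(\rho)\xi|_\rho^2+\eps T.
\]
The normalized cost of reaction $r$ converges to $\iint(h(A_re^{z_r}|A_r)+h(B_re^{-z_r}|B_r))$. By the choice of $z_r$, this equals $\iint\mathsf h(j_r|A_r,B_r)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:LDP}]
We have $\cI\ge0$ by Theorem~\ref{thm:chain}.

\emph{Lower bound.} Let $O$ be open, and let $(\rho,f,j)$ be as in Proposition~\ref{prop:rec} with $\rho\in O$. Then $Q_N(\rho^N\in O)\to1$, and \eqref{eq:entineq} gives
\[
\liminf_{N\to\infty}N^{-d}\log P_N(\rho^N\in O)\ge-\cH(\rho(0)|\rho^\ini)-\cJ(\rho,f,j).
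\]
By Theorem~\ref{thm:chain}, the supremum of the right side over these triples is at least $-\inf_O\cI$.

\emph{A local upper bound.} Let $\rho\in\cX$, and let $B_\delta$ be the open ball of radius $\delta$ around $\rho$. Suppose that, along a subsequence and for some $s<\infty$,
\begin{equation}\label{eq:balls}
\liminf_{N\to\infty}N^{-d}\log P_N(\rho^N\in B_\delta)\ge-s\qquad\text{for all }\delta>0.
\end{equation}
Then \eqref{eq:balls} also holds with some radii $\delta_N\to0$. Conditioning $P_N$ on $\{\rho^N\in B_{\delta_N}\}$ gives an admissible sequence with relative entropy at most $(s+o(1))N^d$. By Proposition~\ref{prop:liminf}, $\cI(\rho)\le s$.

\emph{Upper bound.} Let $C$ be closed, and let $N^{-d}\log P_N(\rho^N\in C)\to-s>-\infty$ along a subsequence. The laws conditioned on $\{\rho^N\in C\}$ are admissible. Along a further subsequence, the corresponding laws of $\rho^N$ converge to a measure carried by $C$. Any point $\rho\in C$ in its support satisfies \eqref{eq:balls}. Hence $\inf_C\cI\le s$.

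\emph{Sublevel sets.} If $\rho^n\to\rho$ and $\cI(\rho^n)\le s$, the lower bound yields \eqref{eq:balls}. So $\{\cI\le s\}$ is closed. On this set, $\cD$ is bounded for nearly optimal fluxes, because $\C$ is superlinear and absorbs the term containing $\omega_r$. Thus $f$ is bounded in $L^2$ and $j$ is uniformly integrable. The paths are therefore equicontinuous, and the Arzel\`a--Ascoli theorem applies.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:zero} and~\ref{cor:GK}]
Let $\rho$ be continuous with $\int_0^T\cS(\rho)\dd t<\infty$. By \eqref{eq:J} and Lemma~\ref{lem:flux}, the infimum in \eqref{eq:I} is attained when finite, and
\begin{multline*}
\cI(\rho)=\cH(\rho(0)|\rho^\ini)+\sup_\psi\Big\{\ell_\rho(\psi)+\iint\nabla\psi\cdot\M(\rho)(\nabla\log\rho-\nabla\psi)\\
-\iint\sum_r\big(A_r(e^{\gamma^r\cdot\psi}-1)+B_r(e^{-\gamma^r\cdot\psi}-1)\big)\Big\}.
\end{multline*}
The functional $\cJ$ vanishes exactly for $f=-\M(\rho)\nabla\log\rho$ and $j_r=A_r-B_r$. This identifies $\{\cI=0\}$, and the rest of Corollary~\ref{cor:zero} follows from Theorem~\ref{thm:LDP}.

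For Corollary~\ref{cor:GK}, take a window that contains $0$ and the sites on which $\lambda$ depends. Use one reaction for each pattern with $\eta_0=0$, namely the flip at $0$. Then $\sum_rA_r=b(u)$ and $\sum_rB_r=d(u)$. The form $c[\xi]=g^\xi$ is solenoidal, so $F=0$ is optimal in \eqref{eq:M}, and $\xi\cdot\M\xi=u(1-u)|\xi_1-\xi_0|^2$. Now put $\varphi=\psi_1-\psi_0$.
\end{proof}

\section{Long-range exchanges}\label{s:range}

\begin{proof}[Proof of Theorem~\ref{thm:range}]
Fix $m$ and $\xi$, and write $p=p_L$. We have $(c[\xi],[\xi])_m=\xi\cdot\M^K\xi$. Optimizing \eqref{eq:M} over multiples of $F$ therefore gives
\begin{equation}\label{eq:gap}
\xi\cdot(\M^K-\M^L)\xi=\sup_F\frac{(c[\xi],\mathrm dF)_m^2}{(c\,\mathrm dF,\mathrm dF)_m}\ge0,
\end{equation}
with the convention $0/0=0$.

\emph{Step 1: Reduction to two-particle terms.} We decompose, orthogonally in $L^2(m\otimes m)$,
\[
2K_{i\ib}(\xi_i-\xi_\ib)=\zeta_i-\zeta_\ib+\Theta_{i\ib},\qquad\Theta_{i\ib}=-\Theta_{\ib i},\qquad\sum_\ib m_\ib\Theta_{i\ib}=0.
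\]
Then $\|\Theta\|^2_{L^2(m\otimes m)}\le C\,\xi\cdot\M^K\xi$. For $z\ne0$ put
\[
a_z=\sum_x\int\Theta_{\eta_0\eta_z}\,\tau_xF\dd\nu_m\in\R^d.
\]
The sum is finite, and $a_{-z}=-a_z$. Since the form $[\zeta]$ is solenoidal,
\begin{equation}\label{eq:pair}
(c[\xi],\mathrm dF)_m=-p\sum_{e\in E_L}e\cdot a_e.
\end{equation}

If all off-diagonal $K_{i\ib}$ agree, then $\Theta=0$ and $\M^0=\M^K$. Otherwise, there are three species whose three coefficients are not all equal. For suitable $\xi$, the cyclic sum of $K_{i\ib}(\xi_i-\xi_\ib)\cdot e_1$ over them is non-zero, so $\Theta\cdot e_1\ne0$ whenever $m>0$. For $L=0$ and $F=\Theta_{\eta_0\eta_{e_1}}\cdot e_1$, the right side of \eqref{eq:pair} equals $-\|\Theta\cdot e_1\|^2\ne0$. This proves (i).

\emph{Step 2: A Poincar\'e inequality.} Let $L\ge2$. If $z\ne0$ and $z+e\ne0$, translation and exchange invariance give
\[
a_{z+e}-a_z=\int\Theta_{\eta_{-z}\eta_0}\,(\mathrm dF)_e\dd\nu_m.
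\]
For different $z$, the functions $\Theta_{\eta_{-z}\eta_0}$ are orthogonal in each component. Let $\mathsf B_L=\{z\in\Z^d:0<|z|_\infty\le L\}$. Bessel's inequality yields
\[
Y:=\sum_{\substack{z,z'\in\mathsf B_L\\|z-z'|_\infty\le L}}|a_z-a_{z'}|^2\le2\|\Theta\|^2\sum_{e\in E_L}\|(\mathrm dF)_e\|^2\le\frac Cp\|\Theta\|^2(c\,\mathrm dF,\mathrm dF)_m.
\]
Any two points of $\mathsf B_{L/2}$ are within distance $L$, and $a$ has mean zero on this set. So $\sum_{z\in\mathsf B_{L/2}}|a_z|^2\le CL^{-d}Y$. Each $z\in\mathsf B_L$ is within distance $L$ of all points of $\mathsf B_{L/2}$ in its closed orthant, and there are at least $L^d/C$ of these. Averaging over them gives $\sum_{z\in\mathsf B_L}|a_z|^2\le CL^{-d}Y$.

\emph{Step 3: Conclusion.} Since $p\sum_e|e|^2=d$, identity \eqref{eq:pair} gives
\[
(c[\xi],\mathrm dF)_m^2\le dp\sum_{e\in E_L}|a_e|^2\le CL^{-d}\,(\xi\cdot\M^K\xi)\,(c\,\mathrm dF,\mathrm dF)_m.
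\]
With \eqref{eq:gap}, this proves the bounds on $\M^L$. For large $L$, the two dissipation functionals are therefore finite on the same triples, and $|\cD^L-\cD^K|\le CL^{-d}\cD^K$. Since $\omega_r=0$ and $-\log|I|\le\cE\le0$, we have $\cD^K\le\cL^K+\log|I|$. Taking infima over the fluxes completes the proof of (ii).
\end{proof}

\end{document}
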